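\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\def\lo{\longrightarrow}
\def\Lam{\Lambda}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\cO{{\cal O}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fa{{\mathfrak a}}

\begin{document}
\title{Globalization of deformations of normal surface singularities:
the formulas of Laufer and Wahl in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

$${\rm ABSTRACT}$$
Let $(X,x)$ be a normal surface singularity over an algebraically closed field.
We prove that every deformation of $(X,x)$ over a complete noetherian local ring
occurs in a flat projective family whose closed fiber has no other singular point.
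The base may have positive or mixed characteristic, and the deformation may be the
semi-universal one. We deduce the formulas of Laufer and Wahl for the $\ell$-adic Euler
characteristic of the Milnor fiber of any smoothing over a complete discrete valuation ring.
In contrast, Steenbrink's inequality $\chi\geq 1+2p_g$ fails by an arbitrarily large amount,
both in characteristic $p$ and in mixed characteristics $(0,p)$, for every prime $p$.

$${\bf Contents}$$
\noindent\S\ref{sec:intro}. Introduction\\
\S\ref{sec:proj}. Generic projections and three-term complexes\\
\S\ref{sec:det}. Finite determinacy\\
\S\ref{sec:glob}. Globalization\\
\S\ref{sec:euler}. Euler characteristics of Milnor fibers\\
\S\ref{sec:ineq}. Steenbrink's inequality\\
References

\section{Introduction}\label{sec:intro}

The Euler characteristic of the Milnor fiber of a smoothing of a complex normal surface
singularity can be computed from a resolution. This paper settles the corresponding problem
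in positive and in mixed characteristic. We begin by recalling the complex theory.

Let $k$ be an algebraically closed field and let $x$ be a closed point of a normal surface
$X/k$ which is smooth outside $x$. Let $\rho\colon\wt X\lo X$ be the minimal resolution and
let $E$ be the reduced fiber over $x$. Set
$$p_g:=\dim_kR^1\rho_*\cO_{\wt X},\qquad h^1(-K):=\dim_kR^1\rho_*\omega_{\wt X}^{-1}.$$
Let $\Delta$ be the exceptional ${\mathbb Q}$-divisor which has the same degree as
$K_{\wt X}$ on every exceptional curve, and set $K^2:=\Delta^2$.

Assume for the moment that $k={\mathbb C}$ and that $M$ is the Milnor fiber of a smoothing
of $(X,x)$. Greuel and Steenbrink \cite{gs} proved that $b_1(M)=0$, so that
$\chi(M)=1+\mu$ with $\mu=b_2(M)$. If $(X,x)$ is Gorenstein, then
\begin{equation*}
\chi(M)=\chi(E)+12p_g+K^2. \tag{1.0.1}\label{eqn:laufer}
\end{equation*}
This is due to Laufer \cite{la} for hypersurfaces and to Steenbrink \cite{st} in general.
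Wahl \cite{w} obtained (\ref{eqn:laufer}), and a version without the Gorenstein hypothesis,
for smoothings which occur in a projective family with no further singularity.
Looijenga \cite{lo} then proved that every one-parameter complex smoothing has this property.
Steenbrink \cite{st}, extending work of Durfee \cite{du}, also showed that the positive and
the null parts of the intersection form of $M$ have total dimension $2p_g$. In particular,
\begin{equation*}
\chi(M)\geq 1+2p_g. \tag{1.0.2}\label{eqn:st}
\end{equation*}

In characteristic $p>0$ one has Deligne's formula for an isolated critical point of a
function \cite{de}, and its consequence $\mu\geq 2\delta-r+1$ for plane curves
(\cite{mw}; see \cite{gp} for a survey). For surfaces, Wahl's computation uses only the
Riemann--Roch theorem, and so the problem is to globalize the smoothing. This is not
difficult for complete intersections, whose equations can be perturbed freely. In general
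the equations cannot be perturbed freely, and in mixed characteristic the uniformizer of
the base cannot be moved in a pencil.

Our main result removes this difficulty over an arbitrary base.

\begin{theo}[{\bf Globalization}]\label{theo:glob}
Let $\Lam$ be a complete noetherian local ring with residue field $k$.
Let $A$ be a complete noetherian local flat $\Lam$-algebra such that
$A\otimes_\Lam k\simeq\wh\cO_{X,x}$. Then there exist a flat projective $\Lam$-scheme
${\cal Z}$ and a closed point $z$ of its closed fiber $Z$ such that
$Z\setminus\{z\}$ is a smooth surface and $\wh\cO_{{\cal Z},z}\simeq A$ as $\Lam$-algebras.
\end{theo}

Taking for $A$ the semi-universal deformation, we obtain one projective surface which
globalizes all the deformations of $(X,x)$ at once. Even for $k={\mathbb C}$ this says more
than the surface case of Looijenga's theorem, where the surface may depend on the smoothing.

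Let $V$ be a complete discrete valuation ring with residue field $k$. By a {\it smoothing}
of $(X,x)$ over $V$ we mean a flat $V$-scheme ${\cal X}$ of finite type with closed fiber
$X$ such that ${\cal X}\setminus\{x\}$ is smooth over $V$. Here $X$ may be replaced by an
\'etale neighborhood of $x$. For a prime $\ell$ invertible in $k$, the cohomology of the
{\it Milnor fiber} $M$ is the stalk $H^i(M):=(R^i\Psi{\mathbb Q}_\ell)_x$ of the nearby
cycles. Let $j$ and $j_0$ be the inclusions of the complements of $x$ in ${\cal X}$ and in
$X$. Following Wahl, set
$$\alpha:=\dim_k{\rm Coker}\bigl((j_*\omega_{{\cal X}/V}^{-1})\otimes_Vk
\lo j_{0*}\omega_X^{-1}\bigr).$$

\begin{theo}[{\bf Formulas of Wahl and Laufer}]\label{theo:formula}
For every smoothing over $V$,
\begin{equation*}
\chi(M)=\chi(E)+13p_g-h^1(-K)+\alpha. \tag{1.2.1}\label{eqn:wahl}
\end{equation*}
If $K_{\cal X}$ is ${\mathbb Q}$-Cartier, for example if $(X,x)$ is Gorenstein, then
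\begin{equation*}
\chi(M)=\chi(E)+12p_g+K^2. \tag{1.2.2}\label{eqn:qg}
\end{equation*}
\end{theo}

Nothing is assumed about the characteristic or about tameness of the monodromy.
The inequality (\ref{eqn:st}) does not extend, even when the generic fiber has
characteristic zero:

\begin{theo}[{\bf Failure of Steenbrink's inequality}]\label{theo:fail}
Assume that $k$ has characteristic $p>0$. For every integer $n$ there is a normal surface
singularity over $k$ which has a smoothing over $k[[\pi]]$ and a smoothing over a finite
extension of $W(k)$, both satisfying $\chi(M)<2p_g-n$.
\end{theo}

Let us explain the proof of (\ref{theo:glob}). A generic projection of the germ to
four-dimensional space is an embedding outside a set which is finite over $\Lam$. The module
$N$ which measures the defect is finite over $\Lam$ as well, and hence is already a sheaf on
${\mathbb P}^4_\Lam$. The ring $A$ can be recovered from finitely many local sections of a
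second syzygy of $N$. We approximate these by general global sections.
The description of subschemes of codimension two by syzygies is classical, and we borrow it
from Rao \cite{r} and Decker--Ein--Schreyer \cite{des}. The smoothness of a general
degeneracy locus goes back to Kleiman \cite{kl}. Our approximation step is the Newton
iteration of Tougeron \cite{t} and Elkik \cite{el}, applied to a complex.

The method is limited to surfaces, because the double locus of a generic projection to
codimension two is no longer finite in higher dimensions. We also note that
(\ref{theo:formula}) concerns $\chi(M)$. We pass to $b_2(M)$ only for rational and for
hypersurface singularities, in (\ref{coro:rat}) and (\ref{coro:hyp}).

The paper is arranged as follows.
In \S\ref{sec:proj} we attach a three-term complex to $A$.
In \S\ref{sec:det} we show that this complex is finitely determined.
In \S\ref{sec:glob} we prove (\ref{theo:glob}).
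In \S\ref{sec:euler} we prove (\ref{theo:formula}) and its corollaries.
In \S\ref{sec:ineq} we prove (\ref{theo:fail}).

\bigskip\noindent
{\bf Notations.}
(1) The maximal ideal of a local ring $B$ is denoted by $\fm_B$.

(2) For a scheme $Y$ of finite type over a separably closed field, $\chi(Y)$ is its
$\ell$-adic Euler characteristic. For a coherent sheaf, $\chi$ has its usual meaning.

(3) We write $R:=\Lam[[t_1,\ldots,t_4]]$ and $\partial_i:=\partial/\partial t_i$, and we set
$R_0:=R\otimes_\Lam k$ and $A_0:=A\otimes_\Lam k$.

(4) We write ${\mathbb P}:={\mathbb P}^4_\Lam$. The origin of
${\mathbb A}^4_k\subset{\mathbb P}$ is denoted by $o$, so that
$\wh\cO_{{\mathbb P},o}=R$. We trivialize $\cO(1)$ on ${\mathbb A}^4_\Lam$.

\section{Generic projections and three-term complexes}\label{sec:proj}

In this section we describe $A$ by a complex of free $R$-modules, one of whose
two differentials extends to ${\mathbb P}$. Let $\Lam$ and $A$ be as in (\ref{theo:glob}).

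\begin{lemm}\label{lemm:proj}
There is a finite local homomorphism $R\lo A$ of $\Lam$-algebras whose cokernel $N$ is a
finite $\Lam$-module.
\end{lemm}
\begin{proof}
We may assume that $X$ is closed in ${\mathbb A}^e_k$ and that $x$ is the origin.
Let $f\colon X\lo{\mathbb A}^4_k$ be a general linear map. It is finite by Noether
normalization. To kill a given nonzero vector is a condition of codimension $4$ on a linear
map to $k^4$. The pairs of distinct points of $X$ form a family of dimension $4$, and the
tangent directions of $X\setminus\{x\}$ form a family of dimension $3$. Hence $f$ identifies
only finitely many pairs of points and is unramified outside $x$. So $f$ is a closed
immersion over the complement of a finite set. Completing at the origin, we obtain a finite
homomorphism $R_0\lo A_0$ whose cokernel has finite length.

Lift the images of the $t_i$ to $A$. By Nakayama's lemma for complete rings, $A$ is finite
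over $R$ and $N$ is finite over $\Lam$.
\end{proof}

Fix such a homomorphism and let $I$ be its kernel.

\begin{lemm}\label{lemm:end}
The $R$-module $A$ has projective dimension $2$, and
${\rm End}_R({\rm Ext}^2_R(A,R))=A$.
\end{lemm}
\begin{proof}
The ring $A_0$ is a normal domain of dimension $2$, hence Cohen--Macaulay. Therefore it has
projective dimension $2$ over $R_0$, and ${\rm Ext}^i_{R_0}(A_0,R_0)=0$ for $i\neq2$.
Since $R$ and $A$ are flat over $\Lam$, the minimal free resolution of $A$ reduces to that of
$A_0$. By \cite[22.5]{ma}, applied to the dual of this resolution,
${\rm Ext}^i_R(A,R)=0$ for $i\neq2$. Thus $A$ is perfect of grade $2$. The functor
${\rm Ext}^2_R(-,R)$ is a duality on such modules, and so it suffices to prove that
${\rm End}_R(A)=A$.

Let $g\in{\rm End}_R(A)$. The difference between $g$ and multiplication by $g(1)$ factors
through $N$. The image of ${\rm Ann}_R(N)$ in $R_0$ contains a power of the maximal ideal.
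Hence some element of ${\rm Ann}_R(N)$ is nonzero in the domain $A_0$, and by flatness it is
a nonzerodivisor on $A$. Consequently ${\rm Hom}_R(N,A)=0$.
\end{proof}

We shall use the following observation twice. An $R$-module which is finite over $\Lam$ is
a finite $\Lam[t_1,\ldots,t_4]$-module. Its support is finite over $\Lam$, hence closed in
${\mathbb P}$, and has no closed point other than $o$. It therefore defines a coherent sheaf
on ${\mathbb P}$, whose completed stalk at $o$ is the original module.

Let ${\cal N}$ be the sheaf defined by $N$. Choose an exact sequence
\begin{equation*}
{\cal P}_1\overset{\psi}{\lo}{\cal P}_0\lo{\cal N}\lo0 \tag{2.2.1}\label{eqn:pres}
\end{equation*}
in which ${\cal P}_0$ and ${\cal P}_1$ are finite sums of line bundles. Denote their
completed stalks at $o$ by $P_0$ and $P_1$. Lift $P_0\lo N$ to $A$. This gives a surjection
$R\oplus P_0\lo A$, whose kernel $Q$ fits into an exact sequence
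$$0\lo I\lo Q\lo\psi(P_1)\lo0.$$
Lift $\psi$ to a map $P_1\lo Q$. Add to ${\cal P}_1$ some copies of $\cO_{\mathbb P}$ on
which $\psi$ is zero, and send the new basis vectors of $P_1$ to generators of $I$. Then
$P_1\lo Q$ is surjective. Its kernel is a free module $P_2=R^r$ by (\ref{lemm:end}).
We obtain a resolution
$$0\lo P_2\overset{\varphi}{\lo}P_1\lo R\oplus P_0\lo A\lo0.$$
Dividing by the summand $R$, we obtain a complex
\begin{equation*}
C\colon\quad P_2\overset{\varphi}{\lo}P_1\overset{\psi}{\lo}P_0 \tag{2.2.2}\label{eqn:c}
\end{equation*}
with $H_2(C)=0$, $H_1(C)\simeq I$ and $H_0(C)=N$. Note that
${\rm rank}\,P_1-{\rm rank}\,P_0=r+1$. By (\ref{lemm:end}),
\begin{equation*}
A={\rm End}_R({\rm Coker}\,\varphi^\vee). \tag{2.2.3}\label{eqn:recover}
\end{equation*}

\section{Finite determinacy}\label{sec:det}

In this section we show that a complex which is close to $C$ becomes isomorphic to $C$ after
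a change of coordinates. Fix bases of $P_0$, $P_1$ and $P_2$. Set
$$H:={\rm Hom}(P_2,P_1)\oplus{\rm Hom}(P_1,P_0),\qquad d:=(\varphi,\psi)\in H.$$
Let $D$ be the kernel of the map
$$L\colon H\lo{\rm Hom}(P_2,P_0),\qquad L(a,b):=\psi a+b\varphi.$$
Set ${\mathfrak g}:=R^4\oplus\bigoplus_{i=0}^2{\rm End}(P_i)$ and define
$\kappa\colon{\mathfrak g}\lo H$ by
$$\kappa(\xi,u):=\sum_{i=1}^4\xi_i\partial_id+[u,d],\qquad
[u,d]:=(u_1\varphi-\varphi u_2,\ u_0\psi-\psi u_1).$$
Since $\psi\varphi=0$, the image of $\kappa$ lies in $D$. Set $T:=D/\kappa({\mathfrak g})$.
Thus $T$ is the quotient of ${\rm Ext}^1_R(C,C)$ by the classes of
$\partial_1d,\ldots,\partial_4d$. These classes do not depend on the bases, because
$$\partial_i(gdg^{-1})=g(\partial_id)g^{-1}+[(\partial_ig)g^{-1},gdg^{-1}].$$
The same holds over any localization of $R$.

\begin{lemm}\label{lemm:t}
The module $T$ is finite over $\Lam$.
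\end{lemm}
\begin{proof}
It suffices to show that $T/\fm_\Lam T$ has finite length. Let $\fp\neq\fm_R$ be a prime
ideal of $R$ which contains $\fm_\Lam$. We show that $T_\fp=0$.

Because $N_\fp=0$, the complex $C_\fp$ is quasi-isomorphic to $I_\fp$ placed in degree $1$,
and $A_\fp=R_\fp/I_\fp$. If $A_\fp=0$, then ${\rm Ext}^1(C_\fp,C_\fp)=0$.
Otherwise $(A_0)_\fp$ is a regular quotient of $(R_0)_\fp$ of codimension $2$. Since $k$ is
perfect, Nagata's Jacobian criterion \cite[\S30]{ma} shows that this quotient is defined by
two elements whose Jacobian matrix with respect to $\partial_1,\ldots,\partial_4$ has rank
$2$ at $\fp$. By flatness, they lift to a regular sequence $f,g$ which generates $I_\fp$.

In suitable bases $C_\fp$ is therefore the direct sum of
$$R_\fp\overset{(g,-f)}{\lo}R_\fp^2$$
and of complexes $R_\fp\overset{1}{\lo}R_\fp$. Hence
${\rm Ext}^1(C_\fp,C_\fp)=(R_\fp/I_\fp)^2$, and the class of $\partial_id$ is
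$(\partial_ig,-\partial_if)$. These four classes generate, since the Jacobian matrix has
rank $2$.
\end{proof}

Set $J:={\rm Ann}_R(T)\cap(t_1,\ldots,t_4)$. The ring $R/J$ embeds into
${\rm End}_\Lam(T)\times\Lam$, and so it is finite over $\Lam$.

\begin{prop}[{\bf Finite determinacy}]\label{prop:det}
There is an integer $m_0$ with the following property. Let $d'=(\varphi',\psi')\in H$
satisfy $\psi'\varphi'=0$ and $d'-d\in J^{m_0}H$. Then there exist a $\Lam$-automorphism
$\sigma$ of $R$ and $g\in\prod_i{\rm GL}(P_i)$ such that $g\sigma(d')g^{-1}=d$.
Consequently ${\rm End}_R({\rm Coker}\,\varphi'^\vee)\simeq A$ as $\Lam$-algebras.
\end{prop}
\begin{proof}
By the Artin--Rees lemma there is an integer $c\geq0$ such that, for all $m\geq c$,
$$L(H)\cap J^m{\rm Hom}(P_2,P_0)\subset J^{m-c}L(H),\qquad D\cap J^mH\subset J^{m-c}D.$$
Set $m_0:=2c+3$. Assume that $d'=d+e$ with $e=(a,b)\in J^mH$ and $m\geq m_0$.

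The equation $\psi'\varphi'=0$ says that $L(e)=-ba$, which has entries in $J^{2m}$. Hence
$L(e)=L(e_1)$ for some $e_1\in J^{2m-c}H$. Set $n:=m-c-1\geq2$. Since $JT=0$, we have
$$e-e_1\in D\cap J^mH\subset J^{m-c}D\subset\kappa(J^n{\mathfrak g}).$$
Write $e-e_1=\kappa(\xi,u)$ with $(\xi,u)\in J^n{\mathfrak g}$. Since
$J^2\subset(t_1,\ldots,t_4)^2$, the substitution $\tau(t_i):=t_i-\xi_i$ is a
$\Lam$-automorphism of $R$. It is congruent to the identity modulo $J^n$, and so it
preserves $J$. By Taylor's formula,
$$\tau(d)\equiv d-\sum\xi_i\partial_id \mod J^{2n}H.$$
The entries of $e$ are sums of products of $m$ elements of $J$. Hence
$\tau(e)-e\in J^{m-1+n}H\subset J^{2n}H$. We conclude that
$$d'':=(1-u)\tau(d')(1-u)^{-1}\equiv d+e-\kappa(\xi,u)\equiv d\mod J^{2n}H.$$
The element $d''$ is again a complex, and $2n\geq m+1$.

Repeat this step. The integers $n$ tend to infinity and $R$ is $J$-adically complete, so the
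composite substitutions and the composite changes of bases converge to some $\sigma$ and
$g$. They are invertible, being congruent to the identity modulo $(t_1,\ldots,t_4)^2$, and
$g\sigma(d')g^{-1}=d$. The last assertion follows from (\ref{eqn:recover}).
\end{proof}

\section{Globalization}\label{sec:glob}

In this section we prove (\ref{theo:glob}).
Let ${\cal G}$ be the kernel of $\psi$ in (\ref{eqn:pres}). Near every closed point
$y\neq o$ of ${\mathbb P}$, it is a subbundle of ${\cal P}_1$ of rank $r+1$. Its completed
stalk at $o$ is $G:={\rm Ker}(P_1\lo P_0)$, and $\varphi$ is an element of $G^r$.

Let ${\cal J}\subset\cO_{\mathbb P}$ be the ideal of the closed subscheme
${\rm Spec}(R/J)$, and let $m=m_0$ be as in (\ref{prop:det}). Then
$H^0({\mathbb P},{\cal G}/{\cal J}^m{\cal G})=G/J^mG$. Fix an integer $a$ so large that
$H^1({\mathbb P},{\cal J}^m{\cal G}(a))=0$ and that ${\cal J}^m{\cal G}(a-1)$ is generated
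by global sections. The set
$$\Sigma:=\{s\in H^0({\mathbb P},{\cal G}(a))^r\mid s\equiv\varphi \mod J^mG^r\}$$
is then a coset of $H^0({\mathbb P},{\cal J}^m{\cal G}(a))^r$. Near a closed point
$y\neq o$, an element of $\Sigma$ is a matrix of size $(r+1)\times r$. Recall that the
matrices of this size and of rank $r-1$ form a smooth variety of codimension $2$.

\begin{lemm}\label{lemm:bertini}
There exists $s\in\Sigma$ such that, at each closed point $y\neq o$ of ${\mathbb P}$,
one of the following holds$:$

$(1)$ $s(y)$ has rank $r$.

$(2)$ $s(y)$ has rank $r-1$, and the restriction of $s$ to ${\mathbb P}^4_k$ is transversal
at $y$ to the variety of matrices of rank $r-1$.
\end{lemm}
\begin{proof}
Every closed point of ${\mathbb P}$ lies in ${\mathbb P}^4_k$. Set
$F:=H^0({\mathbb P},{\cal J}^m{\cal G}(a))\otimes_\Lam k$. Multiplying generators of
${\cal J}^m{\cal G}(a-1)$ by linear forms, we see that the jet map
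$$F\lo{\cal G}(a)\otimes\cO_{{\mathbb P}^4_k,y}/\fm_y^2$$
is surjective for $y\neq o$.

A jet of a matrix can violate both (1) and (2) in two ways. Its value may have rank at most
$r-2$, which is a condition of codimension $6$ (or is impossible). Otherwise its value has
rank $r-1$ and its normal derivative, a matrix of size $2\times4$, has rank less than $2$.
This is a condition of codimension $2+3=5$.

Fix $s_0\in\Sigma$. Since $y$ moves in a variety of dimension $4$, the pairs
$(v,y)\in F^r\times({\mathbb P}^4_k\setminus\{o\})$ such that $s_0+v$ violates both
conditions at $y$ form a constructible set of dimension less than $\dim F^r$. Choose $v$
outside its projection, lift $v$ to $H^0({\mathbb P},{\cal J}^m{\cal G}(a))^r$, and add the
lift to $s_0$.
\end{proof}

\begin{proof}[Proof of {\rm (\ref{theo:glob})}]
Let $s$ be as in (\ref{lemm:bertini}), and regard it as a map
$\cO_{\mathbb P}^r\lo{\cal P}_1(a)$. Define a coherent $\cO_{\mathbb P}$-algebra by
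$${\cal A}:={\cal E}nd_{\cO_{\mathbb P}}({\rm Coker}\,s^\vee).$$

Near a point of type (1), we have ${\cal A}=0$. Near a point $y$ of type (2), row and column
operations give ${\rm Coker}\,s^\vee\simeq\cO_{\mathbb P}/(f,g)$. The transversality says
that $df$ and $dg$ are linearly independent on ${\mathbb P}^4_k$ at $y$. Hence
${\cal A}=\cO_{\mathbb P}/(f,g)$ is smooth over $\Lam$ of relative dimension $2$ near $y$.

At $o$, the section $s$ gives a map $\varphi'\colon P_2\lo P_1$ with $\psi\varphi'=0$ and
$\varphi'\equiv\varphi$ modulo $J^m$. By (\ref{prop:det}), applied to $(\varphi',\psi)$,
the completed stalk of ${\cal A}$ at $o$ is isomorphic to $A$.

We have now examined every closed point of ${\mathbb P}$. It follows that ${\cal A}$ is
commutative and flat over $\Lam$. The scheme
${\cal Z}:=\underline{\rm Spec}_{\mathbb P}({\cal A})$ is finite over ${\mathbb P}$, hence
projective over $\Lam$. Since $A$ is local, ${\cal Z}$ has exactly one point $z$ over $o$.
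The pair $({\cal Z},z)$ has the required properties.
\end{proof}

\section{Euler characteristics of Milnor fibers}\label{sec:euler}

In this section we prove (\ref{theo:formula}). Once the smoothing has been globalized,
the computation is that of Wahl \cite{w}, with nearby cycles in place of the topological
Milnor fiber.

Let ${\cal X}/V$ be a smoothing, and let $({\cal Z},z)$ be any pair as in
(\ref{theo:glob}) for $\Lam=V$ and $A=\wh\cO_{{\cal X},x}$. By Artin's approximation theorem
\cite[(2.6)]{a1}, the pointed $V$-schemes $({\cal X},x)$ and $({\cal Z},z)$ have a common
\'etale neighborhood. Hence they have the same invariants $H^i(M)$, $E$, $p_g$, $h^1(-K)$,
$K^2$ and $\alpha$. Every point of the nonsmooth locus of ${\cal Z}/V$ specializes to $z$,
and so this locus is contained in $\{z\}$.

Let $Y$ be the geometric generic fiber of ${\cal Z}$ and let $\rho\colon\wt Z\lo Z$ be the
minimal resolution. Both $Y$ and $\wt Z$ are smooth projective surfaces. The vanishing cycles
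are supported at $z$. Hence the proper base change theorem gives
\begin{equation*}
\chi(Y)=\chi(Z)-1+\chi(M),\qquad\chi(\wt Z)=\chi(Z)-1+\chi(E). \tag{5.0.1}\label{eqn:add}
\end{equation*}

\begin{proof}[Proof of {\rm (\ref{theo:formula})}]
By flatness and the Leray spectral sequence,
$$\chi(\cO_Y)=\chi(\cO_Z)=\chi(\cO_{\wt Z})+p_g.$$
Noether's formula $12\chi(\cO_S)=K_S^2+\chi(S)$ holds for a smooth projective surface $S$ in
any characteristic. Applying it to $Y$ and $\wt Z$ and using (\ref{eqn:add}), we obtain
\begin{equation*}
\chi(M)-\chi(E)=12p_g-(K_Y^2-K_{\wt Z}^2). \tag{5.0.2}\label{eqn:noether}
\end{equation*}

Let $j$ and $j_0$ now denote the inclusions of the complements of $z$. The sheaves
${\cal L}:=j_*\omega^{-1}_{{\cal Z}/V}$ and ${\cal L}_0:=j_{0*}\omega_Z^{-1}$ are coherent.
The first is flat over $V$, and ${\cal L}\otimes_Vk$ is a subsheaf of ${\cal L}_0$ of
colength $\alpha$. By the Riemann--Roch theorem on $Y$,
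\begin{equation*}
K_Y^2+\chi(\cO_Y)=\chi(\omega_Y^{-1})=\chi({\cal L}_0)-\alpha. \tag{5.0.3}\label{eqn:rr1}
\end{equation*}

We claim that $\rho_*\omega_{\wt Z}^{-1}={\cal L}_0$. A nonzero section of ${\cal L}_0$ near
$z$ is a rational section of $\omega^{-1}_{\wt Z}$. Write its divisor as $B+B'$, where $B$ is
exceptional and $B'$ is effective without exceptional components. For each exceptional curve
$E_i$, the minimality of $\rho$ gives $B\cdot E_i\leq-K_{\wt Z}\cdot E_i\leq0$. Since the
intersection matrix is negative definite, $B$ is effective. This proves the claim.
By the Riemann--Roch theorem on $\wt Z$,
\begin{equation*}
K_{\wt Z}^2+\chi(\cO_{\wt Z})=\chi({\cal L}_0)-h^1(-K). \tag{5.0.4}\label{eqn:rr2}
\end{equation*}
Subtracting (\ref{eqn:rr2}) from (\ref{eqn:rr1}) gives
$K_Y^2-K_{\wt Z}^2=h^1(-K)-\alpha-p_g$. Now (\ref{eqn:wahl}) follows from
(\ref{eqn:noether}).

Assume that $j_*\omega^{\otimes n}_{{\cal Z}/V}$ is invertible for some $n>0$. Its
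self-intersection number is the same on both fibers. Its pull-back to $\wt Z$ is the class
$n(K_{\wt Z}-\Delta)$. Hence $K_Y^2=(K_{\wt Z}-\Delta)^2=K_{\wt Z}^2-K^2$, and
(\ref{eqn:qg}) follows from (\ref{eqn:noether}).
\end{proof}

\begin{coro}[{\bf Rational singularities}]\label{coro:rat}
Assume that $(X,x)$ is rational and that $\rho$ contracts $\nu$ curves. Then, for every
smoothing, $b_2(M)=\nu-h^1(-K)+\alpha$. If $K_{\cal X}$ is ${\mathbb Q}$-Cartier, then
$b_2(M)=\nu+K^2$. In particular, such a smoothing can exist only if $\nu+K^2$ is a
nonnegative integer.
\end{coro}
\begin{proof}
Here $p_g=0$ and $\chi(E)=\nu+1$. By Artin's vanishing theorem, $H^i(M)=0$ for $i>2$.
It remains to show that $b_0(M)=1$ and $b_1(M)=0$.

For a finite extension $V'$ of $V$, the ring $\cO^h_{{\cal X},x}\otimes_VV'$ is a normal
henselian local domain. Hence $b_0(M)=1$. Let ${\cal U}'$ be the punctured spectrum of this
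ring and let $U$ be that of $\cO^h_{X,x}$. Then ${\cal U}'$ is regular and $U$ is a regular
divisor on it. By Abhyankar's lemma, $H^1(M,{\mathbb Z}/\ell^n)$ is the increasing union of
the images of the groups $H^1({\cal U}',{\mathbb Z}/\ell^n)$.

A connected finite \'etale cover of ${\cal U}'$ is the punctured spectrum of an excellent
normal local ring of dimension $3$. By Grothendieck's connectedness theorem
\cite[XIII, 2.1]{sga2}, it remains connected over $U$. Hence
$H^1({\cal U}',{\mathbb Z}/\ell^n)$ injects into
$H^1(U,{\mathbb Z}/\ell^n)\simeq{\rm Pic}(U)[\ell^n]$. The group ${\rm Pic}(U)$ is finite for
a rational singularity \cite[\S17]{li}. So the order of $H^1(M,{\mathbb Z}/\ell^n)$ is
bounded independently of $n$, and $b_1(M)=0$.
\end{proof}

The next corollary is the analogue for surfaces of the inequality $\mu\geq2\delta-r+1$.

\begin{coro}[{\bf Hypersurfaces}]\label{coro:hyp}
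Let $f\in k[x_1,x_2,x_3]$ vanish at the origin and have an isolated critical point there.
Let $\mu(f)$ be the length of its local Jacobian ring, and let ${\rm Sw}$ be the Swan
conductor of $H^2(M)$. Then the invariants of $X=\{f=0\}$ satisfy
$$1+\mu(f)=\chi(E)+12p_g+K^2+{\rm Sw}.$$
Thus $1+\mu(f)\geq\chi(E)+12p_g+K^2$, with equality if and only if the monodromy is tame.
\end{coro}
\begin{proof}
The vanishing cycles of $f$ are concentrated in degree $2$, and Deligne's formula \cite{de}
says that $\mu(f)=b_2(M)+{\rm Sw}$. Apply (\ref{eqn:qg}).
\end{proof}

\section{Steenbrink's inequality}\label{sec:ineq}

In this section $k$ has characteristic $p>0$ and $W:=W(k)$. We first move a smoothing from
characteristic $p$ to mixed characteristic. Here we use (\ref{theo:glob}) over a base of
higher dimension.

\begin{prop}[{\bf Change of characteristic}]\label{prop:lift}
Let ${\cal X}$ be a smoothing of $(X,x)$ over $V=k[[\pi]]$. Then $(X,x)$ has a smoothing
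over a finite extension $V'$ of $W$ whose Milnor fiber $M'$ satisfies $\chi(M')=\chi(M)$.
\end{prop}
\begin{proof}
An isolated singularity has a semi-universal formal deformation over $W$, and its
deformations are the same as those of an affine neighborhood with no other singular point
\cite{a3}. Let $\Lam\lo A$ be this deformation of $\wh\cO_{X,x}$, and let ${\cal Z}/\Lam$ be
given by (\ref{theo:glob}). Let $\Omega\subset{\rm Spec}(\Lam)$ be the open set over which
${\cal Z}$ is smooth. The smoothing ${\cal X}$ is induced by a homomorphism $\Lam\lo V$, and
${\cal Z}\otimes_\Lam V$ is a globalization of ${\cal X}$. By the beginning of
\S\ref{sec:euler}, the kernel $\fq$ of $\Lam\lo V$ belongs to $\Omega$.

We claim that $\Lam_\fq$ is a domain in which $p\neq0$. This is an instance of Artin's
openness of versality \cite{a2}; we recall the argument. Write $\Lam=P/\fa$, where $P$ is a
power series ring over $W$. Let ${\rm Spec}(B)$ be an affine neighborhood of $z$ in
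${\cal Z}$. The obstruction to lifting $B$ to $P/\fa^2$ lies in the finite $B$-module
$T^2(B/\Lam,B\otimes_\Lam\fa/\fa^2)$, which vanishes over $\Omega$. So it is killed by some
$c\in\Lam\setminus\fq$. Let $\Lam'$ be the push-out of the extension $P/\fa^2$ of $\Lam$
along $c\colon\fa/\fa^2\lo\fa/\fa^2$. Then $B$ lifts to $\Lam'$. By versality, the
surjection $\Lam'\lo\Lam$ of $W$-algebras has a section.

The difference of the two resulting maps $P\lo\Lam'$ is a $W$-derivation
$\delta\colon P\lo\fa/\fa^2$ with $\delta(f)=cf$ for $f\in\fa$. Let $f_1,\ldots,f_h$ be a
minimal system of generators of $\fa_\fq$. Modulo $\fq$, the elements $\delta(f_i)$ are
linearly independent, while $\delta$ kills $p$ and $\fq^2$. Moreover $p\notin\fq^2P_\fq$,
since $P/pP$ is regular. Hence $p,f_1,\ldots,f_h$ is part of a regular system of parameters
of $P_\fq$. This proves the claim.

Thus there is a prime ideal $\fp\subset\fq$ with $p\notin\fp$. The punctured spectrum of
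$\Lam/\fp$ is a Jacobson scheme. Hence there is a prime ideal $\fq'\supset\fp$ such that
$\fq'\in\Omega$, $p\notin\fq'$ and $\dim\Lam/\fq'=1$. Let $V'$ be the normalization of
$\Lam/\fq'$. It is finite over $W$, and ${\cal Z}\otimes_\Lam V'$ is a smoothing of $(Z,z)$.
The points $\fq$ and $\fq'$ lie in the same connected component of $\Omega$, so the geometric
fibers of ${\cal Z}$ over them have the same Euler characteristic. By (\ref{eqn:add}),
$\chi(M')=\chi(M)$.
\end{proof}

Next we compute the two sides of (\ref{eqn:st}) for the classical smoothing of a cone by
hyperplane sections of a larger cone.

\begin{lemm}\label{lemm:cone}
Let $S$ be a connected smooth projective surface over $k$ with $H^1(S,\cO_S)=0$. Then there
is a normal surface singularity with a smoothing over $V=k[[\pi]]$ such that
$$\chi(M)-2p_g=\frac{5c_2(S)-c_1^2(S)}{6}.$$
\end{lemm}
\begin{proof}
Choose $\cO_S(1)$ so ample that $\Gamma:=\bigoplus_{m\geq0}H^0(S,\cO_S(m))$ is generated in
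degree $1$ and that $H^1(S,\cO_S(m))=0$ for all $m\in{\mathbb Z}$. This is possible by Serre
vanishing, Serre duality and the hypothesis. Let $f\in\Gamma_1$ define a smooth connected
curve $B$ of genus $g$. Then $\Gamma/f\Gamma=\bigoplus_{m\geq0}H^0(B,\cO_B(m))$ is normal.
Let $X$ be its spectrum and let $x$ be the vertex.

The total space of $\cO_B(-1)$ is a resolution of $X$. For each $m$ there is an exact sequence
$$0\lo H^1(B,\cO_B(m))\lo H^2(S,\cO_S(m-1))\lo H^2(S,\cO_S(m))\lo0.$$
Using these for $m\geq1$, we obtain
$$p_g=\sum_{m\geq0}h^1(B,\cO_B(m))=g+h^2(S,\cO_S)=g+\chi(\cO_S)-1.$$

Let $w$ be a variable of degree $1$ and set
${\cal Z}:={\rm Proj}((\Gamma\otimes_kV)[w]/(f-\pi w))$. This scheme is flat over $V$. Its
generic fiber is the base change of $S$. Its closed fiber is the projective cone over $B$, in
which the complement of the vertex is a line bundle over $B$. So ${\cal Z}$ is a smoothing of
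$(X,x)$, and (\ref{eqn:add}) gives $\chi(M)=c_2(S)-(2-2g)$. Therefore
$\chi(M)-2p_g=c_2(S)-2\chi(\cO_S)$. The lemma follows from Noether's formula.
\end{proof}

\begin{proof}[Proof of {\rm (\ref{theo:fail})}]
We use the following theorem of Urz\'ua \cite{u}. Over any algebraically closed field of
characteristic $p>0$, the ratios $c_1^2(S)/c_2(S)$ of the minimal surfaces $S$ of general
type with $c_2(S)>0$ and $H^1(S,\cO_S)=0$ are dense in $[2,\infty)$.

We may assume that $n\geq0$. Choose such a surface with $c_1^2(S)/c_2(S)>5+6n$. By
(\ref{lemm:cone}) there is a smoothing over $k[[\pi]]$ with
$\chi(M)-2p_g<-nc_2(S)\leq-n$. By (\ref{prop:lift}) the same singularity has a smoothing
over a finite extension of $W$ with the same Euler characteristic.
\end{proof}

\end{document}
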